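\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}
\newcommand{\f}{\varphi}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Stable transition layers]{Stable solutions of the free boundary Allen--Cahn problem up to dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stable solutions of the free boundary Allen--Cahn problem with Euclidean energy growth are one-dimensional in dimension $n\le 7$. We also obtain uniform curvature estimates for stable transition layers of bounded energy, everywhere if $n\le 7$ and outside a set of dimension $n-8$ in general.
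\end{abstract}
\maketitle

\section{Introduction}

We study stable solutions
$$u:D\to[-1,1],\qquad D\subset\R^n,$$
of the free boundary Allen--Cahn problem
\begin{equation}\label{op}
\triangle u=0\quad\mbox{in }\Om:=\{|u|<1\},\qquad |\nabla u|=1\quad\mbox{on }\p\Om\cap D.
\end{equation}
Solutions are classical: $u$ is continuous, $\Om$ lies locally on one side of a smooth boundary, and $u$ is smooth up to this boundary. Near a free boundary point one of the functions $1\pm u$ solves the one-phase problem, while at large scales $\Om$ is expected to be a thin layer around a minimal hypersurface. Thus \eqref{op} contains both of the problems whose analogy is used by Jerison and Savin in \cite{JS}.

The associated energy, considered by Caffarelli and C\'ordoba \cite{CC}, is
$$E(u,B)=\int_B|\nabla u|^2+\chi_{\{|u|<1\}}\,dx.$$
A solution is stable if the second variation of $E$ is nonnegative, that is (see \cite{CJK,CFFS}),
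\begin{equation}\label{stab}
\int_{\p\Om}Hf^2\,d\sigma\le\int_\Om|\nabla f|^2\,dx\qquad\mbox{for all }f\in C_0^\infty(D).
\end{equation}
Here $H=-\p_\nu|\nabla u|$ is the mean curvature of $\p\Om$, and $\nu$ is the interior normal.

For the one-phase problem the critical dimension is now known. Stable cones are flat for $n=3$ \cite{CJK}, for $n=4$ \cite{JS} and, by the recent preprint \cite{O1}, for $n=5,6$. There is a singular minimizing cone for $n=7$ \cite{DJ}. Entire stable solutions are classified for $n\le6$ in \cite{CFFS,FRS,LZ}. The corresponding question for \eqref{op} is the stable De Giorgi conjecture, which predicts that entire stable solutions are one-dimensional for $n\le7$.

We prove the conjecture in this whole range, for solutions whose energy grows like the area of a hyperplane.

\begin{thm}\label{main}
Let $u$ be a solution to \eqref{op} in $\R^n$ such that, for some $\Lambda$,
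\begin{equation}\label{gr}
E(u,B_R)\le\Lambda R^{n-1}\qquad\mbox{for all }R\ge1.
\end{equation}
If $n\le7$ and $u$ is stable, then $u$ is one-dimensional. The same holds if $n\le8$ and $u_n>0$ in $\Om$.
\end{thm}

The stable case was known for $n\le3$ and the monotone case for $n\le4$, by the work of Chan, Fern\'andez-Real, Figalli and Serra \cite{CFFS}. Their theorem does not need \eqref{gr}, and we have not been able to remove this hypothesis in higher dimensions. Minimizers were classified for $n\le7$ by Valdinoci \cite{V}, following the method of Savin \cite{Sa}. Our restrictions on $n$ match the known counterexamples: Liu, Wang and Wei \cite{LWW} constructed a nontrivial minimizer in $\R^8$, and Kamburov \cite{K} a nontrivial monotone solution in $\R^9$. For the smooth Allen--Cahn equation, stable solutions are classified in $\R^3$ in \cite{C+,L+}, and in $\R^4$ under \eqref{gr} in \cite{FS}. A proof of De Giorgi's conjecture in $\R^8$ for that equation has been announced in \cite{O2}.

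Theorem \ref{main} follows from a local result, which is the analogue for \eqref{op} of the Schoen--Simon compactness theorem \cite{SS}.

\begin{thm}\label{comp}
Let $n\ge2$, and let $u_j$ be stable solutions in $B_{R_j}$ with $R_j\to\infty$ and $E(u_j,B_{R_j})\le\Lambda R_j^{n-1}$. Along a subsequence, the sets $R_j^{-1}\ov\Om_j$ converge locally in $B_1$, in the Hausdorff sense, to a set $M$. This set is a smooth embedded stable minimal hypersurface outside a relatively closed set $\Sigma$ of Hausdorff dimension at most $n-8$, and $\Sigma=\emptyset$ if $n\le7$. For each compact $K\subset B_1\setminus\Sigma$ there is $C$ such that, for large $j$,
$$|D^2u_j|+\big||\nabla u_j|-1\big|\le C/R_j\qquad\mbox{in }\Om_j\cap R_jK.$$
\end{thm}

\begin{cor}\label{curv}
Let $n\le7$, and let $u$ be a stable solution in $B_R$ with $E(u,B_R)\le\Lambda R^{n-1}$. If $R\ge C(\Lambda)$, then
$$|D^2u|\le C(\Lambda)/R,\qquad|\nabla u|\ge1/2\qquad\mbox{in }\Om\cap B_{R/2}.$$
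\end{cor}

Equivalently, the level sets of stable critical points of $\int\eps|\nabla u|^2+\eps^{-1}\chi_{\{|u|<1\}}$ with bounded energy have uniformly bounded curvature in the interior as $\eps\to0$. This holds also for $n=7$, where the one-phase problem itself has singularities. Estimates for layers that are already known to be graphical, and varifold convergence of general critical points, are studied in \cite{An,AT}.

As in \cite{JS}, the proof rests on an explicit subsolution of the linearized equation. Ours involves only first derivatives:
$$G=\Big(u_1^2+\dots+u_{n-1}^2+\frac1{16n}(1-|\nabla u|^2)^2\Big)^{1/2}.$$
It vanishes exactly where $\nabla u=\pm e_n$, so it is insensitive to the number and the orientation of the layers. It satisfies the linearized boundary condition, and $G\triangle G\ge c\,|D^2u|^2$. This pointwise inequality controls all the necks that could join two layers, whatever their size. We therefore need no multiscale analysis of necks as in \cite{CFFS,FRS,LZ}, and no classification of one-phase solutions.

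The function $G$ is a free boundary counterpart of the tilt in Schoen's inequality \cite{SS}, and is closest to the capillary tilt function of Wang and Zhang \cite{WZ}. The idea of deriving a sheeting theorem from such an inequality by De Giorgi iteration is due to Bellettini \cite{B}.

In Section \ref{s2} we discuss the linearized equation and prove a Sobolev type inequality in $\Om$ with a universal constant. In Section \ref{s3} we prove the inequality for $G$ and show that solutions with small tilt split into layers. In Section \ref{s4} we study the limit hypersurface and prove the theorems.

\section{Preliminaries}\label{s2}

Constants $c,C$ depend only on $n$ unless stated otherwise. Volume integrals are taken inside $\Om$. We write
$$p=\nabla u,\qquad A=D^2u,\qquad\delta=\frac{1-|p|^2}2,\qquad w=1-\delta=\frac{1+|p|^2}2,$$
so that $\nabla w=Ap$ and $\triangle w=|A|^2$.

\subsection{The linearized equation}
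On $\p\Om$ we have $\nu=\pm p$, and $w=1$. Hence $Ap=\nabla w=-H\nu$, and
\begin{equation}\label{bd}
p_\nu+Hp=0,\qquad w_\nu+Hw=0,\qquad\delta=0\qquad\mbox{on }\p\Om.
\end{equation}

\begin{lem}\label{sub}
Let $u$ be stable. Let $v$ be locally Lipschitz on $\ov\Om\cap D$ and smooth near $\{v\ge0\}$, with $v_\nu+Hv=0$ on $\p\Om\cap\{v>0\}$. Then, for all Lipschitz $\eta$ with compact support in $D$,
$$\int v^+\triangle v\;\eta^2\le\int(v^+)^2|\nabla\eta|^2.$$
\end{lem}

\begin{proof}
Integration by parts gives
$$\int|\nabla(v^+\eta)|^2=\int(v^+)^2|\nabla\eta|^2-\int v^+\triangle v\;\eta^2+\int_{\p\Om}H(v^+\eta)^2,$$
and we apply \eqref{stab} to $f=v^+\eta$.
\end{proof}

For $v=w$ we obtain
\begin{equation}\label{sz}
\int w|A|^2\eta^2\le\int w^2|\nabla\eta|^2.
\end{equation}

\subsection{The gradient bound}
We need a local form of the known bound $|\nabla u|\le1$ for entire solutions.

\begin{lem}\label{mod}
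If $u$ is a solution in $B_R$, $R\ge4$, and $0\in\Om$, then $\delta(0)\ge-Ce^{-cR}$.
\end{lem}

\begin{proof}
We first show that $|p|\le C$ in $\Om\cap B_{R-2}$. Let $d$ be the distance from a point $x$ of this set to $\p\Om$. If $d\ge1$, we use the interior gradient estimate. Otherwise $B_d(x)$ touches $\p\Om$ at a point where, say, $u=-1$. The function $1+u$ is positive and harmonic in $B_d(x)$, and has slope $1$ at that point. Harnack's inequality then gives $1+u(x)\le Cd$, hence $|p(x)|\le C$.

The function $v=(-\delta)^+$, extended by zero, is subharmonic, and $|p|>1$ where $v>0$. Let $\f=v\eta$ with $\eta$ a cutoff. Since $\f=0$ on $\p\Om$, we have $\int\f^2|p|^2=-2\int u\,\f\,p\cdot\nabla\f$. Therefore
$$\int\f^2\le\int\f^2|p|^2\le4\int|\nabla\f|^2\le4\int v^2|\nabla\eta|^2.$$
Thus $I(r)=\int_{B_r}v^2$ satisfies $I(r)\le\frac45I(r+1)$. We conclude that $v(0)^2\le CI(1)\le C(4/5)^RR^n$.
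\end{proof}

In the rest of this section and in Section \ref{s3}, $u$ is a solution in $B_{2R}$ and $R$ is larger than a dimensional constant. In particular
\begin{equation}\label{dl}
\delta\ge-1/R,\qquad 1/2\le w\le11/10\qquad\mbox{in }\Om\cap B_R.
\end{equation}

\subsection{Monotonicity and the Sobolev inequality}
The stress tensor
$$T=wI-p\otimes p=\big(|p|^2I-p\otimes p\big)+\delta I$$
has eigenvalues $w,\dots,w,\delta$, and $|\delta|\le w$. It is divergence free in $\Om$, and $T\nu=0$ on $\p\Om$. Hence
\begin{equation}\label{T}
\int T:\nabla X=0
\end{equation}
for all Lipschitz vector fields $X$ on $\ov\Om$ with compact support in $B_R$.

On $\p\Om$ the field $u\nabla u$ equals the outer normal. So for $\f\ge0$ with compact support in $B_R$,
$$\int_{\p\Om}\f=\int\mathrm{div}(\f\,u\nabla u)\le C\int(|\nabla\f|+\f).$$
The Euclidean Sobolev inequality, applied to $\f\chi_\Om$, then gives
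\begin{equation}\label{S}
\|\f\|_{L^{n/(n-1)}(\Om)}\le C\int(|\nabla\f|+\f).
\end{equation}

Let $U\subset\Om$, $U\subset\subset B_R$, be a set of finite perimeter in $\Om$, and let $\sigma$ be its perimeter measure in $\Om$. Fix $x$ and put $m(r)=\int_{U\cap B_r(x)}w$. We approximate $\chi_{U\cap B_r(x)}$ by smooth functions $\f$, and use \eqref{T} with $X(y)=\f(y)(y-x)$, as well as \eqref{S}. For a.e.\ $r$ we find
\begin{align}
(n-1)m+\int_{U\cap B_r(x)}\delta&\le rm'+2r\,\sigma(B_r(x)),\label{m1}\\
m^{(n-1)/n}&\le C\big(m'+m+\sigma(B_r(x))\big).\label{m2}
\end{align}
The same inequalities hold for $U=\Om$, with $\sigma=0$, as long as $B_r(x)\subset B_R$.

\begin{prop}\label{sob}
a) If $x\in\ov\Om$, $r\ge1$ and $B_r(x)\subset B_R$, then $|\Om\cap B_r(x)|\ge cr^{n-1}$.

b) Let $\f$ be Lipschitz with compact support in $B_R$. If $V:=|\Om\cap\{\f\ne0\}|\le R^{n-1}$, then
$$\int\f^2\le CR^2\big(R^{1-n}V\big)^{2/n}\int|\nabla\f|^2.$$
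\end{prop}

\begin{proof}
We follow the covering argument of Michael and Simon \cite{MS}. Suppose that $1\le\rho\le R^2$ and
\begin{equation}\label{small}
m(r)>0,\qquad\sigma(B_r(x))\le m(r)/\rho\qquad\mbox{for all }0<r\le\rho.
\end{equation}
By \eqref{m2}, $m^{(n-1)/n}\le C(m'+m)$, which implies $m(1)\ge c$. By \eqref{m1} and \eqref{dl},
\begin{equation}\label{lm}
(\log m)'\ge\frac{n-1}r-\frac2{Rr}-\frac2\rho.
\end{equation}
Integrating from $1$ to $\rho$, we get $m(\rho)\ge c_1\rho^{n-1}$ with $c_1=c_1(n)$. For $U=\Om$ this proves a).

For b), let $|U|\le V$ and $\rho=1+(2V/c_1)^{1/(n-1)}\le R^2$. Since $m(\rho)\le2V<c_1\rho^{n-1}$, condition \eqref{small} fails. So each density point $x$ of $U$ has a radius $r\le\rho$ with $m(r)<\rho\,\sigma(B_r(x))$. Besicovitch's covering theorem gives $|U|\le C\rho\,\sigma(\Om)$. If $V$ is smaller than a dimensional constant, we use instead $|U|\le CV^{1/n}\sigma(\Om)$, which follows from \eqref{S}. In both cases
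$$|U|\le C\big(V^{1/n}+V^{1/(n-1)}\big)\sigma(\Om)\le CR\big(R^{1-n}V\big)^{1/n}\sigma(\Om).$$
We apply this to $U=\Om\cap\{\f^2>t\}$, and conclude by the coarea formula and the Cauchy--Schwarz inequality.
\end{proof}

Next we show that $|\nabla u|$ is close to $1$ on average.

\begin{lem}\label{eq}
If $|\Om\cap B_R|\le\Lambda R^{n-1}$, then
$$R^{1-n}\int_{B_{R/4}}|\delta|\le\frac{C\Lambda^2}{\log R}.$$
\end{lem}

\begin{proof}
Take $U=\Om$ and $x\in\Om\cap B_{R/2}$. By \eqref{lm} with $\rho=R/4$, we have $m(r)\le C\Lambda r^{n-1}$ for $1\le r\le R/4$. Since $|\delta|\le\delta+2/R$, \eqref{m1} gives
$$r^{-n}\int_{B_r(x)}|\delta|\le(r^{1-n}m)'+\frac{C\Lambda}{Rr},\qquad\mbox{hence}\qquad\int_1^{R/4}r^{-n}\int_{B_r(x)}|\delta|\,dy\,dr\le C\Lambda.$$
We integrate over $x\in\Om\cap B_{R/2}$ and obtain
$$\int_{B_{R/4}}|\delta(y)|\int_1^{R/4}r^{-n}|\Om\cap B_r(y)|\,dr\,dy\le C\Lambda^2R^{n-1}.$$
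By Proposition \ref{sob} a), the inner integral is at least $c\log R$.
\end{proof}

\section{The function $G^2=|\nabla'u|^2+\kappa\delta^2$}\label{s3}

In this section $\nabla'u=(u_1,\dots,u_{n-1})$, and
$$G:=\big(|\nabla'u|^2+\kappa\delta^2\big)^{1/2},\qquad\kappa:=\frac1{4n}.$$

\subsection{The interior inequality}

\begin{prop}\label{int}
For any harmonic function $u$,
$$G\,\triangle G\ge\frac\kappa{16}|A|^2\qquad\mbox{in the set }\{G>0\}.$$
\end{prop}

\begin{proof}
At a given point we rotate the first $n-1$ coordinates so that $p=ge_1+u_ne_n$, where $g=|\nabla'u|$. Let
$$b^2:=\sum_{1<i<n}|Ae_i|^2.$$
Differentiating $G^2$, we find
\begin{align*}
G\nabla G&=g\,Ae_1-\kappa\delta\,Ap,\\
G\triangle G+|\nabla G|^2&=b^2+|Ae_1|^2+\kappa|Ap|^2-\kappa\delta|A|^2.
\end{align*}
By Lagrange's identity,
$$(g^2+\kappa\delta^2)\big(|Ae_1|^2+\kappa|Ap|^2\big)-|g\,Ae_1-\kappa\delta\,Ap|^2=\kappa|A\xi|^2,\qquad\xi:=\delta e_1+gp.$$
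Therefore
\begin{equation}\label{id}
G\triangle G=b^2+\kappa\Big(\frac{|A\xi|^2}{G^2}-\delta|A|^2\Big).
\end{equation}

The vector $\xi$ lies in the plane spanned by $e_1$ and $e_n$. Since $|p|^2=1-2\delta$,
$$|\xi|^2=\delta^2+2\delta g^2+g^2(1-2\delta)=g^2+\delta^2.$$
Set $t=1$ if $\delta\le1/3$, and $t=5/4$ otherwise. We claim that
\begin{equation}\label{t}
|\xi|^2\ge t\,G^2,\qquad\frac t2-\delta\ge\frac18.
\end{equation}
This is clear if $\delta\le1/3$. If $1/3<\delta\le1/2$, then $g^2\le1-2\delta\le3\delta^2$, so $|\xi|^2/G^2\ge4/(3+\kappa)\ge5/4$, and again \eqref{t} holds.

Let $\alpha=\xi/|\xi|$, and let $\beta$ be a unit vector in the same plane, orthogonal to $\alpha$. Since $A$ has trace zero, $|u_{\alpha\alpha}+u_{\beta\beta}|\le\sqrt n\,b$. Hence
$$|A\beta|^2-|A\alpha|^2\le u_{\beta\beta}^2-u_{\alpha\alpha}^2+b^2\le\sqrt{2n}\,b|A|+b^2.$$
Together with $|A|^2=|A\alpha|^2+|A\beta|^2+b^2$, this gives
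$$|A\alpha|^2\ge\frac12|A|^2-b^2-\sqrt{n/2}\;b|A|.$$
Using \eqref{t} and Young's inequality, we obtain
$$\frac{|A\xi|^2}{G^2}-\delta|A|^2\ge\frac18|A|^2-\frac54b^2-\frac54\sqrt{n/2}\;b|A|\ge\frac1{16}|A|^2-\Big(\frac54+\frac{25n}8\Big)b^2.$$
The last coefficient is at most $4n=1/\kappa$, and the conclusion follows from \eqref{id}.
\end{proof}

\subsection{The boundary condition}
By \eqref{bd}, on $\p\Om\cap\{G>0\}$ we have
$$GG_\nu=\nabla'u\cdot(\nabla'u)_\nu+\kappa\delta\delta_\nu=-HG^2.$$
Thus $v=G-kw$ satisfies $v_\nu+Hv=0$ for every constant $k$. If $k>0$, it is smooth near $\{v\ge0\}$.

By \eqref{dl}, in $\Om\cap B_R$ we have $G\le2$ and $|\nabla G|+|\nabla w|\le C|A|$. If $0<k\le\kappa/64$, Proposition \ref{int} gives
$$\triangle(G-kw)\ge\Big(\frac\kappa{16G}-k\Big)|A|^2\ge\frac\kappa{32G}|A|^2.$$
So if $u$ is stable and $\eta$ is supported in $B_R$, Lemma \ref{sub} yields
\begin{equation}\label{cac}
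\int_{\{f>0\}}\frac fG\,|A|^2\eta^2\le C\int f^2|\nabla\eta|^2,\qquad f=(G-kw)^+.
\end{equation}

\subsection{The pointwise bound}

\begin{prop}\label{dg}
There is $\eps_0(n)>0$ with the following property. If $u$ is stable, $0<k\le\kappa/64$, and
$$R^{1-n}\int_{B_R}G^2\le\eps_0k^2,$$
then $G\le2k$ in $\Om\cap B_{R/2}$.
\end{prop}

\begin{proof}
For $j\ge0$ let
$$k_j=k(1-2^{-j-1}),\qquad r_j=\frac R2(1+2^{-j}),\qquad f_j=(G-k_jw)^+,$$
and
$$a_j=k^{-2}R^{1-n}\int_{B_{r_j}}f_j^2.$$
Let $\eta_j$ be a cutoff supported in $B_{r_j}$, equal to $1$ on $B_{r_{j+1}}$, with $|\nabla\eta_j|\le C2^j/R$. On the set $\{f_{j+1}>0\}$ we have
$$\frac{f_j}G\ge1-\frac{k_j}{k_{j+1}}\ge2^{-j-2},\qquad f_j\ge(k_{j+1}-k_j)w\ge2^{-j-3}k.$$
Let $\f=f_{j+1}\eta_j$. The first bound and \eqref{cac} give
$$\int|\nabla\f|^2\le C\,8^jR^{-2}\int_{B_{r_j}}f_j^2.$$
The second bound gives $|\Om\cap\{\f\ne0\}|\le4^{j+3}a_jR^{n-1}$. As long as $4^{j+3}a_j\le1$, Proposition \ref{sob} b) therefore implies
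$$a_{j+1}\le C\,32^j\,a_j^{1+2/n}.$$
If $a_0\le\eps_0$ is small, then by induction $a_j\le32^{-nj/2}\eps_0$ for all $j$. Hence $G\le kw$ in $\Om\cap B_{R/2}$.
\end{proof}

\subsection{Decomposition into layers}
We write $x=(x',x_n)$ and denote by $B'_r$ the balls in $\R^{n-1}$.

\begin{prop}\label{lay}
There is $k_*(n)>0$ with the following property. Assume that $G\le k_*$ and $|x_n|\le R/8$ in $\Om\cap B_{R/2}$. Then, in the cylinder $Z=B'_{R/4}\times(-R/4,R/4)$, the set $\ov\Om$ is a finite disjoint union of layers
$$\big\{(x',v(x',t)):\ x'\in B'_{R/4},\ |t|\le1\big\},\qquad u(x',v(x',t))=\pm t,$$
with a fixed sign on each layer. The functions $v$ satisfy $|\nabla v-e_n|\le Ck_*$, and for $|x'|\le R/8$,
$$|D^2v|+|D^2u|+|\delta|\le C/R.$$
\end{prop}

\begin{proof}
At each point of $\ov\Om\cap Z$, the vector $p$ is within $Ck_*$ of $\pm e_n$. So
$$(x',u):\ov\Om\cap Z\to B'_{R/4}\times[-1,1]$$
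is a proper local diffeomorphism of manifolds with boundary. It is a finite covering of a simply connected space, and this gives the layers and the bound on $\nabla v$.

Consider one layer. In the variables $(x',t)$, problem \eqref{op} becomes
\begin{equation}\label{hod}
\mathrm{div}\big(\nabla F(\nabla v)\big)=0,\qquad F_n(\nabla v)=0\ \mbox{ for }t=\pm1,\qquad F(q)=\frac{1+|q'|^2}{q_n}+q_n.
\end{equation}
The matrix $a=D^2F(\nabla v)$ satisfies $|a-2I|\le Ck_*$. For $i,l<n$, the functions $z=v_i$ and $z=v_{il}$ solve conormal problems
$$\mathrm{div}(a\nabla z+h)=0,\qquad(a\nabla z+h)\cdot e_n=0\ \mbox{ for }t=\pm1.$$
Here $h=0$ in the first case, and $|h|\le C|\nabla v_i||\nabla v_l|$ in the second.

We extend $z$ to all $t\in\R$ by even reflections. The extension solves an equation of the same form, with measurable coefficients that are still within $Ck_*$ of $2I$. For small $k_*$ the interior $W^{1,q}$ estimates hold for $q=2n$ and $q=4n$, by perturbation of the Calder\'on--Zygmund inequality \cite{Me}. We apply them at scale $R$, first to $v_i$ and then to $v_{il}$. This gives
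$$\|\nabla v_i\|_{4n}\le C/R,\qquad\|\nabla v_{il}\|_{2n}\le C/R^2,$$
where the norms are $L^q$ averages over $B'_{R/6}\times(-1,1)$. Morrey's inequality in $x'$, for each fixed $t$, now gives
$$\int_{-1}^1\sup_{|x'|<R/6}|\nabla v_i|^{2n}\,dt\le CR^{-2n}.$$
By \eqref{hod}, $|v_{tt}|\le C\sum_{i<n}|\nabla v_i|$. So on cubes of unit size $\|D^2v\|_{L^{2n}}\le C/R$, and $a$ is bounded in $C^{1/2}$. The Schauder estimates for the conormal problem on these cubes give $|\nabla v_i|\le C/R$. Hence $|D^2v|+|D^2u|\le C/R$. Finally, $\delta=0$ for $t=\pm1$ and $|\nabla\delta|\le C/R$, so $|\delta|\le C/R$.
\end{proof}

\section{The limit hypersurface}\label{s4}

\subsection{Limit varifolds}
Let $u_j$ be as in Theorem \ref{comp}. We define measures $\mu_j$ and $(n-1)$-varifolds $V_j$ in $B_1$ by
$$\mu_j(\f)=R_j^{1-n}\int_{\Om_j}\f\Big(\frac x{R_j}\Big)dx,\qquad V_j(\f)=R_j^{1-n}\int_{\Om_j}\f\Big(\frac x{R_j},p^\perp\Big)|p|^2dx.$$
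We apply the results of Section \ref{s2} in balls of radius comparable to $R_j$. By Lemma \ref{eq}, $\delta\to0$ in $L^1_{loc}(\mu_j)$. Along a subsequence, $V_j\to V$ and $\mu_j\to\|V\|$. We call any $V$ obtained in this way, for some $\Lambda$, a \emph{limit varifold}, and we put $M=\mathrm{spt}\|V\|$.

By \eqref{T}, $V$ is stationary. By Proposition \ref{sob} a), $R_j^{-1}\ov\Om_j\to M$ locally in the Hausdorff sense, and the density of $V$ is at least $c$ on $M$. We use the following standard facts about stationary varifolds with such a lower density bound (see \cite{Al,Si,W}).

\begin{enumerate}
\item[(i)] They are rectifiable, and have tangent cones at each point of the support. If the density ratio at a point is constant, the varifold is a cone.
\item[(ii)] Call the subspace of translations that preserve a cone its spine. The tangent cones to a cone at points outside its spine have strictly larger spines.
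\item[(iii)] The points at which all tangent cones have spines of dimension at most $d$ form a set of Hausdorff dimension at most $d$.
\end{enumerate}

By a diagonal argument, a tangent cone to a limit varifold, restricted to $B_1$, is again a limit varifold. We say that a cone is \emph{flat} if it is a constant multiple of a hyperplane. Let $\Sigma$ be the set of points of $M$ at which no tangent cone is flat.

\begin{prop}\label{reg}
The set $\Sigma$ is relatively closed, and $M\setminus\Sigma$ is a smooth embedded stable minimal hypersurface on which $V$ has locally constant multiplicity. Each point of $M\setminus\Sigma$ has a neighborhood in which, for large $j$, the set $R_j^{-1}\ov\Om_j$ consists of rescaled layers as in Proposition \ref{lay}, with $R$ a fixed multiple of $R_j$.
\end{prop}

\begin{proof}
Suppose that a tangent cone at $x_0$ is supported on $\{x_n=0\}$, and translate $x_0$ to the origin. Let $N$ denote the unit normal to the planes of $V$. For a suitable small $r$, we have $M\cap B_r\subset\{|x_n|<r/10\}$, and
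$$r^{1-n}\int_{B_{2r}}(1-N_n^2)\,dV$$
is as small as we wish. Since $\delta\to0$ in $L^1_{loc}(\mu_j)$, Propositions \ref{dg} and \ref{lay} apply to $u_j$ with $R=rR_j$ for all large $j$.

The number of layers is bounded, by the energy bound, and we pass to a subsequence along which it is constant. For each layer, a subsequence of the functions $R_j^{-1}v(R_jx',t)$ converges in $C^1(B'_{r/8})$ and weakly in $W^{2,2}$ to a $C^{1,1}$ function $\bar v$ independent of $t$. Since
$$(1-2\delta)v_t^2=1+|\nabla'v|^2,$$
we have $v_t\to(1+|\nabla\bar v|^2)^{1/2}$ uniformly. So the layer contributes to $V$ the graph of $\bar v$ with multiplicity $2$. Integrating \eqref{hod} in $t$ gives
$$\mathrm{div}_{x'}\int_{-1}^1\frac{\nabla'v}{v_t}\,dt=0.$$
Hence $\bar v$ solves the minimal surface equation and is smooth. The limit graphs are ordered, so by the strong maximum principle any two of them coincide or are disjoint. This proves all the assertions except stability.

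Let $\eta\in C_0^\infty(B_1\setminus\Sigma)$. By \eqref{sz},
\begin{equation}\label{szj}
\int w\,|R_jA|^2\eta^2\,d\mu_j\le\int w^2|\nabla\eta|^2\,d\mu_j.
\end{equation}
On the support of $\eta$ we have $|p|\to1$ uniformly. The second fundamental forms of the rescaled level sets satisfy $|\II|\le R_j|A|/|p|$. The coarea formula, Fatou's lemma and weak lower semicontinuity on each level set give
$$\int|\II_M|^2\eta^2\,d\|V\|\le\int|\nabla\eta|^2\,d\|V\|.$$
A test function on a component of $M\setminus\Sigma$ extends to such an $\eta$ with zero normal derivative and vanishing near the other components. The multiplicity is constant on the component, so we obtain the stability inequality.
\end{proof}

\subsection{Cones with a spine of dimension $n-2$}
The next proof uses a slicing argument in the spirit of \cite{SS,TW}.

\begin{prop}\label{cl}
If a nonzero limit varifold is a cone invariant under a subspace of dimension $n-2$, then it is flat.
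\end{prop}

\begin{proof}
Write $x=(y,z)\in\R^2\times\R^{n-2}$. By the density bounds, $V$ is a finite sum of half-hyperplanes $\R_+\tau_i\times\R^{n-2}$ with constant multiplicities, where the $\tau_i\in\R^2$ are unit vectors. If all the $\tau_i$ lie on one line, then $V$ is flat because it is stationary. So suppose that $\tau_1\ne\pm\tau_2$. Let $N_i\in\R^2$ be a unit vector orthogonal to $\tau_i$. Below, $C$ may depend on the energy bound, but not on $s$ or $j$.

Fix a small $s>0$, and let $K=\{|y|\le2s,\ |z|\le1/2\}$. For large $j$ we have $\mu_j(K)\le Cs$. Inequality \eqref{szj} holds for every cutoff in $B_1$, so the Cauchy--Schwarz inequality gives
$$R_j^{2-n}\int_{R_jK}|A|\,dx\le C\sqrt s.$$
By Fubini's theorem and the coarea formula in $y$, there are $|z_j|\le R_j/2$ and $t_j\in(-1,1)$ such that
\begin{equation}\label{sl}
\int_{\Gamma_j}|A|\,d\mathcal H^1\le C\sqrt s,\qquad\Gamma_j:=\{y:\ |y|\le2sR_j,\ u_j(y,z_j)=t_j\}.
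\end{equation}

Let $i=1,2$. By Proposition \ref{reg} and the $C^1$ convergence of the layers, $\Gamma_j$ contains a point at distance $o(R_j)$ from $sR_j\tau_i$ where $p=\pm N_i+o(1)$. We follow $\Gamma_j$ from this point in both directions. The curve stays in $\Om_j$, since $|t_j|<1$. As long as $|p\mp N_i|<1/2$, it is a smooth graph over the $\tau_i$ axis, and by \eqref{sl} the variation of $p$ along it is at most $C\sqrt s$. It therefore continues up to the circle $|y|=2sR_j$ in both directions, with
$$|p\mp N_i|\le C\sqrt s.$$
Its endpoints are within $Cs^{3/2}R_j$ of $\pm2sR_j\tau_i$.

For small $s$ the endpoints of the two curves alternate on the circle, so the curves meet. At a common point, $p$ is within $C\sqrt s$ of both $\pm N_1$ and $\pm N_2$. This is impossible when $s$ is small.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{comp}]
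Among the nonzero cones that are limit varifolds and are not flat, if there are any, choose one whose spine has the largest dimension $d$. Write it as $C_0\times\R^d$, with $C_0\subset\R^{n-d}$. By Proposition \ref{cl}, $n-d\ge3$.

By (ii) and the choice of $d$, all tangent cones outside the spine are flat. So by Proposition \ref{reg}, $C_0$ has a smooth embedded cross-section and $C_0\times\R^d$ is stable outside its spine. Slowly varying cutoffs in $\R^d$ show that $C_0$ is stable. By Simons's theorem \cite{S}, a stable minimal hypercone in $\R^k$, $3\le k\le7$, with smooth embedded cross-section is a hyperplane. Hence $d\le n-8$.

It follows that $\Sigma=\emptyset$ for $n\le7$, and by (iii) that $\dim\Sigma\le n-8$ in general. The estimates for $u_j$ follow from Propositions \ref{reg} and \ref{lay} by covering $K\cap M$ with finitely many neighborhoods.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curv}]
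If the statement fails, there are solutions $u_j$ as in Theorem \ref{comp}, and points of $\Om_j\cap B_{R_j/2}$ at which $|D^2u_j|>j/R_j$ or $|\nabla u_j|<1/2$. Since $\Sigma=\emptyset$, this contradicts the theorem with $K=\ov B_{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $n\ge2$ and $\Om\ne\emptyset$. It suffices to show that $D^2u=0$ and $|\nabla u|\ge1/2$ in $\Om$. Indeed, each component of $\Om$ is then a slab on which $u$ is affine, and disjoint slabs are parallel. If $n\le7$ and $u$ is stable, we let $R\to\infty$ in Corollary \ref{curv}.

Now assume that $u_n>0$ in $\Om$. By \eqref{bd} and Hopf's lemma, $u_n>0$ on $\ov\Om$. Then $u$ is stable, because
$$\int|\nabla f|^2\ge\int\nabla u_n\cdot\nabla\Big(\frac{f^2}{u_n}\Big)=\int_{\p\Om}Hf^2.$$
So only the case $n=8$ remains. We apply Theorem \ref{comp} with $u_j=u$ and $R_j\to\infty$. By Lemma \ref{mod}, $\delta\ge0$. By \eqref{m1} and \eqref{gr}, the function $r^{1-n}\int_{B_r}w$ is nondecreasing and bounded. Hence $V$ has constant density ratio at the origin, and is a cone. Since $\Sigma$ is a cone of dimension at most $0$, we have $\Sigma\subset\{0\}$.

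Let $M'$ be a component of $M\setminus\{0\}$. Locally $M'$ is a $C^1$ limit of rescaled level sets of $u$, so it has a local unit normal with $N_n\ge0$. Thus $\f=|N_n|$ is a smooth Jacobi field, homogeneous of degree $0$. On the compact cross-section of $M'$ it satisfies
$$\triangle\f+|\II|^2\f=0,\qquad\mbox{hence}\qquad\int|\II|^2\f=0.$$
By the strong maximum principle, either $\f>0$ or $\f\equiv0$. In the first case $\II\equiv0$. In the second case $\ov{M'}$ is invariant under translations in the direction $e_n$, so it is smooth at the origin too. In both cases $\ov{M'}$ is a hyperplane.

Two distinct hyperplanes through the origin meet away from it. So $V$ is flat and $\Sigma=\emptyset$. The estimates of Theorem \ref{comp} now give $D^2u=0$ and $|\nabla u|=1$ in $\Om$.
\end{proof}

\end{document}
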